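\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\RHom}{RHom}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[Fixed Loci of Antisymplectic Involutions]{Canonical Classes of Fixed Loci of Antisymplectic Involutions and Donaldson Invariants of the Plane}
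\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ample line bundle $L$ of square $2$ on a hyper-K\"ahler manifold of $K3^{[n]}$-type determines an antisymplectic involution. We show that every component of its fixed locus has canonical class numerically equivalent to $3L$ or $-3L$. We deduce that, in every dimension, all components are of general type except for the Fano component found by Flapan, Macr\`i, O'Grady and Sacc\`a. When $L$ has divisibility $1$, we give a product formula for the Hilbert polynomials of the fixed loci. When $L$ has divisibility $2$, we identify the degree of the Fano component with an $SO(3)$ Donaldson invariant of $\bP^2$.
\end{abstract}

\maketitle

\section{Introduction}

A K3 surface with an ample line bundle $L$ of degree $2$ is a double plane. The covering involution fixes a plane sextic, whose canonical class is $3L$. In dimension four the analogous manifolds are double EPW sextics. Their fixed loci are surfaces of general type with $K^2=360$ and $\chi(\cO)=46$, see \cite{Bea}. In dimension eight a different behavior appears: the Lehn--Lehn--Sorger--van Straten eightfold of a cubic fourfold \cite{LLSvS} has an antisymplectic involution, and the cubic itself is a component of the fixed locus.

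Flapan, Macr\`i, O'Grady and Sacc\`a studied these involutions in all dimensions. In \cite{FMOS1} they showed that the fixed locus has one or two components, according to the divisibility of $L$. In \cite{FMOS2} they showed that when there are two components, one of them is a Fano manifold of index $3$. They also showed that the second component in the eightfold is of general type, which answered a question of M.~Lehn. This leaves the problem of deciding whether all the remaining components are of general type. To our knowledge, the EPW surface and the second component in the eightfold were the only known cases.

We solve this problem in all dimensions by computing the canonical class of every component. We then use degenerations to symmetric products and to Uhlenbeck spaces to compute numerical invariants of the fixed loci.

\subsection{The canonical class}
Let $X$ be a hyper-K\"ahler manifold of $K3^{[n]}$-type, $n\geq 2$, with Beauville--Bogomolov--Fujiki form $q$. Let $L$ be an ample line bundle with $q(\ell)=2$, where $\ell=c_1(L)$. The divisibility $e$ of $L$ is the positive generator of $q(\ell,H^2(X,\bZ))$. It equals $1$ or $2$, and $e=2$ occurs only if $4$ divides $n$. By the Torelli theorem, there is a unique automorphism $\tau$ of $X$ such that
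$$\tau^*x=-x+q(x,\ell)\ell,\qquad x\in H^2(X,\bZ).$$
It is an antisymplectic involution, so its fixed locus $F$ is a smooth Lagrangian subvariety. We use the following two facts.

\begin{enumerate}
\item[(A)] $F$ has exactly $e$ connected components \cite{FMOS1}.
\item[(B)] All pairs $(X,L)$ with given $n$ and $e$ are deformation equivalent \cite{Apo,FMOS1}.
\end{enumerate}

In a family of such pairs the fixed loci form a smooth proper family. By (B), it is therefore enough to prove each theorem below for one pair with given $n$ and $e$. We write $\equiv$ for equality of first Chern classes in rational cohomology, and we omit restrictions from the notation.

\begin{Theorem}\label{main}
\leavevmode
\begin{enumerate}
\item If $e=1$, then $K_F\equiv 3L$.
\item If $e=2$, then $F=\Sigma\sqcup Y$ with $K_\Sigma\equiv -3L$ and $K_Y\equiv 3L$.
\end{enumerate}
In particular, every component of $F$ other than the Fano manifold $\Sigma$ has ample canonical bundle.
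\end{Theorem}

The assertion about $\Sigma$ is due to \cite{FMOS2}, and we obtain another proof of it. The main step is the following theorem, which is proved in section 4.

\begin{Theorem}\label{key}
Every component $W$ of $F$ satisfies $K_W\equiv 3L$ or $K_W\equiv -3L$.
\end{Theorem}

To prove Theorem \ref{key}, we realize $X$ as a moduli space of Bridgeland stable objects on a K3 surface $S$, in such a way that $\tau$ is induced by a duality. This duality is the reflection used for stable sheaves by Markman \cite{Mar1} and O'Grady \cite{OG}. Its kernel is the ideal of the diagonal, which is symmetric in the two factors of $S\times S$. The symmetry expresses $T_W-T_W^\vee$, up to a line bundle, in terms of the second Adams operation on the universal object. The Grothendieck--Riemann--Roch formula then gives $c_1(W)$ up to sign. We find the sign from the holomorphic Lefschetz formula.

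\subsection{Hilbert polynomials in divisibility 1}
Let $F_n$ denote the fixed locus when $e=1$ and $\dim X=2n$. Let $F_1$ be a plane sextic with its hyperplane bundle, and let $F_0$ be a point.

\begin{Theorem}\label{hilbert}
For every $k\in\bZ$,
$$\sum_{n\geq 0}\chi(F_n,L^k)\,t^n=\frac{1}{(1-t)^{(k-1)(2k-1)}\,(1+t)^{(k-2)(2k-5)}}.$$
In particular,
$$\sum_{n\geq0}\chi(\cO_{F_n})\,t^n=\frac{1}{(1-t)(1+t)^{10}},\qquad
\sum_{n\geq0}K_{F_n}^n\,\frac{t^n}{n!}=e^{18t+18t^2}.$$
\end{Theorem}

For $n=2$ this recovers the numbers $46$ and $360$. For $n=3$ it gives $\chi(\cO)=-174$ and $K^3=7776$.

\subsection{The degree of the Fano component}
Let $n=4k$. Let $N_k$ be the moduli space of stable torsion free sheaves on $\bP^2$ with rank $2$, $c_1=1$ and $c_2=k+1$. It is smooth, projective and irreducible of dimension $n$. Let $\cE'$ be a universal sheaf, let $h$ be the class of a line, and let $p:N_k\times\bP^2\to N_k$ be the projection. Donaldson's class is
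$$\mu(h)=\tfrac14\,p_*\big((4c_2(\cE')-c_1(\cE')^2)\,h\big)\in H^2(N_k,\bQ).$$

\begin{Theorem}\label{donaldson}
If $e=2$ and $n=4k$, then
$$\int_\Sigma \ell^{\,n}=\int_{N_k}\big(2\mu(h)\big)^n.$$
\end{Theorem}

The numbers on the right are computed in \cite{EG}. For $n=4,8,12$ they are $3$, $232$ and $69525$. The first is the degree of the cubic fourfold.

\section{Lefschetz numbers and degeneration to the symmetric product}

\subsection{The Lefschetz formula}
Lift $\tau$ to an involution of $L$. Over a component $W$ of $F$ the lift acts by a sign $\eta_W$. Define a polynomial in $m$ by
$$P_W(m)=\int_W e^{(m\ell-c_1(W))/2}\td(W).$$

\begin{lemma}\label{lefschetz}
For $m\geq1$ we have $\Tr\big(\tau\,|\,H^0(X,L^m)\big)=\sum_W\eta_W^m\,P_W(m)$.
\end{lemma}

\begin{proof}
The higher cohomology of $L^m$ vanishes. Since $W$ is Lagrangian, its conormal bundle is isomorphic to $T_W$. Let $x_1,\dots,x_n$ be the Chern roots of $T_W$. The contribution of $W$ to the holomorphic Lefschetz formula is $\eta_W^m$ times
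$$\int_We^{m\ell}\prod_{i=1}^n\frac{x_i}{(1-e^{-x_i})(1+e^{x_i})}
=2^{-n}\int_We^{m\ell}\prod_{i=1}^n\frac{x_i}{\sinh x_i}
=\int_We^{m\ell/2}\prod_{i=1}^n\frac{x_i/2}{\sinh (x_i/2)}.$$
The last product equals $e^{-c_1(W)/2}\td(W)$.
\end{proof}

\begin{lemma}\label{fano}
If $K_W\equiv-3L$, then $P_W(1)=0$.
\end{lemma}

\begin{proof}
In this case $P_W(1)=\chi(W,L^{-1})$. Kodaira vanishing gives $H^i(W,L^{-1})=0$ for $i<n$. The group $H^n(W,L^{-1})$ is dual to $H^0(W,K_W\otimes L)$, which is zero because $K_W\otimes L\equiv-2L$.
\end{proof}

\subsection{Smoothing a divisorial contraction}
Degenerations of $(X,L,\tau)$ to singular symplectic varieties are the main tool of \cite{FMOS1,FMOS2}. We use the following version.

\begin{lemma}\label{smoothing}
Let $M$ be a projective manifold of $K3^{[n]}$-type with Picard number $2$. Let $\iota$ be an involution of $M$ which acts as $1$ on $\Pic(M)$ and as $-1$ on $\Pic(M)^\perp$. Let $L$ be a nef line bundle with $q(L)=2$, and suppose that
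$$\rho:M\to Z_0=\Proj\bigoplus_{m\geq0}H^0(M,L^m)$$
contracts a divisor. Then there is a flat family $\cZ\to \mathbb{D}$ over a disc, with a relatively ample line bundle $\cL$ and a fiberwise involution $\iota$ of $(\cZ,\cL)$, such that:
\begin{enumerate}
\item the central fiber is $Z_0$, with the line bundle and involution induced from $M$;
\item for $t\neq0$, the fiber $(Z_t,L_t,\iota)$ is a triple $(X,L,\tau)$ as in section 1.1, where the divisibility is that of $L$ on $M$;
\item for $m\geq1$, the trace of $\iota$ on $H^0(Z_t,L_t^m)$ is independent of $t\in\mathbb{D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a disc $\mathbb{D}\subset\Def(M,L)$ through the origin whose very general member has Picard group $\bZ L$. Let $\pi:\cY\to\mathbb{D}$ be the family and let $\cL$ be the extension of $L$. By Kawamata--Viehweg vanishing and the base point free theorem, after shrinking $\mathbb{D}$ the sheaves $\pi_*\cL^m$ are locally free and commute with base change, and $\cL^m$ is relatively generated for all large $m$. Put $\cZ=\Proj\bigoplus_m\pi_*\cL^m$. Then $\cL$ descends to $\cZ$. The map $Y_t\to Z_t$ is an isomorphism for very general $t$. After shrinking again, it is an isomorphism for all $t\neq0$.

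The family $\cZ$ is pulled back from the Kuranishi family of $Z_0$ by the natural map $f:\Def(M)\to\Def(Z_0)$. By \cite{Nam,Mar2}, $f$ is a finite Galois cover. Its group acts on periods as the group generated by the reflections in the exceptional divisors of $\rho$. Since the Picard number is $2$, there is only one exceptional divisor $E$. Let $R_E$ be its reflection.

On $L^\perp=\bQ E\oplus\Pic(M)_\bQ^\perp$ we have $\iota^*=-R_E$. So $\iota$ and $R_E$ act in the same way on $\Def(M,L)$, and $\iota$ fixes $f(\Def(M,L))$ pointwise. The action of $\iota$ on the Kuranishi family of $Z_0$ therefore induces a fiberwise action on $\cZ$. It preserves the class of $\cL$. Since $H^1(Z_t,\cO)=0$ and the base is a disc, it lifts to an involution of $\cL$. This gives (1), and (3) follows because $\pi_*\cL^m$ is locally free.

The involution acts as $-1$ on the line $H^2(Z_t,\cO)=H^2(Y_t,\cO)$ for $t=0$, hence for all $t$. If $\Pic(Z_t)=\bZ L_t$, it therefore acts as $-1$ on the transcendental lattice $L_t^\perp$. The action on $H^2(Z_t,\bZ)$ is locally constant for $t\neq0$, so (2) follows.
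\end{proof}

\subsection{The symmetric product}
Let $\varphi:S_0\to\bP^2$ be the double cover branched along a very general sextic. Let $\iota$ be the covering involution and $H=\varphi^*\cO(1)$. Then $\Pic(S_0)=\bZ H$ and $H^2=2$.

\begin{proposition}\label{initial}
If $e=1$, then $P_F(m)$ is the coefficient of $t^n$ in
$$(1-t)^{-(m+1)(m+2)/2}\,(1+t)^{-(m-1)(m-2)/2}.$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{smoothing} to $M=S_0^{[n]}$, with the involution induced by $\iota$ and the line bundle induced by $H$. This line bundle has square $2$ and divisibility $1$. The map $\rho$ is the Hilbert--Chow morphism, and
$$H^0(Z_0,L^m)=\Sym^nH^0(S_0,H^m).$$
The eigenspaces of $\iota$ on $H^0(S_0,H^m)$ are $H^0(\bP^2,\cO(m))$ and $H^0(\bP^2,\cO(m-3))$. For even $m$ the eigenvalues are $1$ and $-1$ respectively, whichever lift is chosen. So for even $m>0$ the trace on $H^0(Z_0,L^m)$ is the stated coefficient. By (A) and Lemmas \ref{lefschetz} and \ref{smoothing}, it also equals $P_F(m)$. Both expressions are polynomials in $m$.
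\end{proof}

\section{Moduli spaces of stable objects}

For each $n$ and $e$, we now construct a pair $(X,L)$ on which $\tau$ has a modular description.

\subsection{The duality functor}
Let $S$ be a K3 surface with $\Pic(S)=\bZ h$ and $h^2=2d$, where $h$ is ample. The integer $d$ will be chosen in section 3.3. The Mukai pairing on $H^*(S,\bZ)$ is
$$\langle(r,c,s),(r',c',s')\rangle=cc'-rs'-r's.$$
Let $\Lambda=\bZ\oplus\bZ h\oplus\bZ$ be the algebraic part, and put
$$\lambda=(1,0,-1),\qquad \Lambda_0=\lambda^\perp\cap\Lambda=\{(a,ch,a):a,c\in\bZ\}.$$
Then $\lambda^2=2$ and $\Lambda_0$ has signature $(1,1)$. The reflection in $\lambda$ is $R(r,c,s)=(s,c,r)$.

Let $T$ be the autoequivalence of $D^b(S)$ whose Fourier--Mukai kernel is the ideal sheaf $I_\Delta$ of the diagonal. It fits in a triangle $T(E)\to R\Gamma(E)\otimes\cO_S\to E$. Define an anti-autoequivalence
$$\Phi(E)=T(E^\vee),$$
where $E^\vee$ is the derived dual. On Mukai vectors we have $v(\Phi E)=R\,v(E)$. By definition,
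\begin{equation}\label{eqn:sym}
\RHom(E_1,\Phi E_2)=R\Gamma\big(S\times S,(E_1^\vee\boxtimes E_2^\vee)\otimes I_\Delta\big).
\end{equation}
Let $I_x$ be the ideal sheaf of a point. The complex $R\Gamma(I_x^\vee)$ is one dimensional and lies in degree $0$, and the cone of $\cO_S\to I_x^\vee$ is $\cO_x[-1]$. Hence
\begin{equation}\label{eqn:point}
\Phi(I_x)=\cO_x[-2].
\end{equation}

\subsection{Invariant stability conditions}
We write central charges as $Z=\langle\Omega,\cdot\,\rangle$ with $\Omega\in\Lambda\otimes\mathbb{C}$. We use the following results of Bridgeland \cite[Theorem 1.1 and sections 6, 10, 11]{Bri}.

\begin{enumerate}
\item[(S1)] Consider the vectors $\Omega$ whose real and imaginary parts span a positive plane which is not orthogonal to any class of square $-2$ in $\Lambda$. The distinguished component $\Stab^\dagger(S)$ is a covering space of a connected component $\cP_0^+$ of this set.
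\item[(S2)] Let $z=\xi+i\eta$ with $\eta>0$, and let $\Omega_z=(1,zh,dz^2)$. Suppose that $\langle\Omega_z,\delta\rangle\notin\bR_{\leq0}$ for every $\delta\in\Lambda$ of positive rank and square $-2$. Then there is a stability condition $\sigma_z\in\Stab^\dagger(S)$ with central charge $\Omega_z$, whose heart is the tilt of $\mathrm{Coh}(S)$ at the slope $\xi h^2$. All the sheaves $\cO_x$ are $\sigma_z$-stable of phase $1$.
\item[(S3)] A stability condition with central charge in $\cP_0^+$, for which all $\cO_x$ are stable of the same phase, is determined by its central charge up to an even shift.
\end{enumerate}

For a stability condition $\sigma$, let $\Phi\sigma$ be the stability condition defined as follows. Its semistable objects of phase $\phi$ are the images under $\Phi$ of the $\sigma$-semistable objects of phase $-\phi$. Its central charge is $R\overline{\Omega}$. Observe that
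\begin{equation}\label{eqn:inv}
R\overline{\Omega}=\Omega\qquad\text{if}\quad\Omega\in\Lambda_0\otimes\bR+i\,\bR\lambda .
\end{equation}
By a \emph{chamber} we mean a connected component of the set of vectors of positive square in $\Lambda_0\otimes\bR$ which are not orthogonal to any class of square $-2$ in $\Lambda_0$.

\begin{lemma}\label{stability}
There are a chamber $\mathcal{C}$ and a number $b>0$ with the following property. For every $w\in\mathcal{C}$ there is $\sigma\in\Stab^\dagger(S)$ with central charge $w-ib\lambda$ such that $\Phi\sigma$ is an even shift of $\sigma$.
\end{lemma}

\begin{proof}
Choose a positive integer $N$ with $N^2>d+1$. Let $z=\xi+i\eta$ be given by $\xi=-1/N$, $\eta>0$ and $d|z|^2=1$. We have
$$\mathrm{Im}\,\langle\Omega_z,(a,ch,s)\rangle=2d\eta\,(c+a/N).$$
Suppose that $\delta=(a,ch,s)$ has $a>0$ and $\delta^2=-2$, and that this imaginary part vanishes. Then $N$ divides $a$, and
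$$\langle\Omega_z,\delta\rangle=\frac{a^2d\eta^2-1}{a}\geq\frac{N^2-d-1}{a}>0.$$
So $\sigma_z$ exists by (S2).

The sheaf $I_x$ lies in the heart of $\sigma_z$, and the imaginary part of its central charge is the least possible positive value $2d\eta/N$. A subobject violating the stability of $I_x$ must therefore have phase $1$. Objects of phase $1$ are extensions of zero dimensional sheaves and of objects $G[1]$ with $G$ a sheaf. They have no nonzero maps to $I_x$. Thus all $I_x$ are $\sigma_z$-stable of the same phase.

Rotate and rescale $\sigma_z$ to obtain a stability condition $\sigma_0$ with central charge
$$z^{-1}\Omega_z=(d\bar z,h,dz)=w_0-ib\lambda,\qquad w_0=(d\xi,h,d\xi),\quad b=d\eta .$$
By (\ref{eqn:point}), all $\cO_x$ are $\Phi\sigma_0$-stable of the same phase. By (\ref{eqn:inv}) and (S3), $\Phi\sigma_0$ is an even shift of $\sigma_0$.

Since $w_0-ib\lambda\in\cP_0^+$, the vector $w_0$ lies in a chamber $\mathcal{C}$. Join $w_0$ to $w$ by a path $w_t$ in $\mathcal{C}$. The path $w_t-ib\lambda$ lies in $\cP_0^+$, so by (S1) it lifts to a path $\sigma_t$ starting at $\sigma_0$. The path $\Phi\sigma_t$ has the same central charges. By uniqueness of lifts, it is an even shift of $\sigma_t$.
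\end{proof}

\subsection{Moduli spaces}
Choose a large integer $r$ prime to $2n-2$, and put
$$d=\frac{r^2+n-1}{e^2},\qquad v=(r,eh,r),\qquad u=(de,rh,de).$$
Here $d$ is an integer, because $r$ is odd and $4$ divides $n$ when $e=2$. The following properties are immediate.

\begin{enumerate}
\item[(V1)] $v\in\Lambda_0$ and $v^2=2n-2$.
\item[(V2)] $\langle v,\Lambda\rangle=\bZ$. In particular $v$ is primitive.
\item[(V3)] $v\equiv\lambda$ modulo $2$ if and only if $e=2$.
\item[(V4)] The orthogonal complement of $v$ in $\Lambda_0$ is $\bZ u$, and $u^2=-2d(n-1)$.
\end{enumerate}

By (V4), $v$ lies in a chamber. The group generated by $-1$ and the reflections in the classes of square $-2$ in $\Lambda_0$ acts transitively on chambers, and it preserves (V1)--(V4). After applying an element of this group to $v$ and $u$, we may assume that $v\in\mathcal{C}$. Let $\sigma$ be the stability condition given by Lemma \ref{stability} for $w=v$. Then $Z(v)=v^2$ is real and positive.

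\begin{lemma}
If $r$ is large, every $\sigma$-semistable object with Mukai vector $v$ is stable.
\end{lemma}

\begin{proof}
Let $a$ be the Mukai vector of a stable factor of a strictly semistable object. Then $a^2\geq-2$, and $Z(a)$ is real with $0<Z(a)<Z(v)$. So $a\in\Lambda_0$ and $0<\langle a,v\rangle<v^2$. Since $v$ is primitive, the vector $v^2a-\langle a,v\rangle v$ is a nonzero integer multiple of $u$. Its square is
$$(v^2)^2a^2-v^2\langle a,v\rangle^2\geq-2(v^2)^2-(v^2)^3 .$$
This bound depends only on $n$, so it contradicts (V4) when $d$ is large.
\end{proof}

Let $X$ be the moduli space of $\sigma$-stable objects with Mukai vector $v$ and phase $0$. We use the following results of Bayer and Macr\`i \cite{BM}, which build on \cite{Yos}. The space $X$ is a projective manifold of $K3^{[n]}$-type. By (V2) there is a universal object $\cE$ on $X\times S$. Pairing with the $H^2(X)\otimes H^*(S)$ component of $v(\cE)$ gives a Hodge isometry
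$$\theta:v^\perp\to H^2(X,\bZ).$$
Finally, one of the two classes $\pm\theta\big(\mathrm{Im}(\Omega/\langle\Omega,v\rangle)\big)$ is ample.

For us $\Omega=v-ib\lambda$. So there is an ample line bundle $L$ with $\ell=\pm\theta(\lambda)$ and $q(\ell)=2$. Since $H^*(S,\bZ)$ is unimodular, $\lambda$ has divisibility $2$ in $v^\perp$ exactly when $\lambda\equiv v$ modulo $2$. By (V3), $L$ has divisibility $e$. Let $p:X\times S\to X$ be the projection. The product of $\lambda$ and $\sqrt{\td(S)}=(1,0,1)$ in $H^*(S)$ is $1$, so
\begin{equation}\label{eqn:ell}
\ell=\pm\,p_*\ch_3(\cE).
\end{equation}

By Lemma \ref{stability}, some even shift $\Psi=\Phi[2j]$ preserves the $\sigma$-stable objects of phase $0$. Since $Rv=v$, it induces an automorphism of $X$.

\begin{proposition}\label{modular}
The automorphism induced by $\Psi$ is $\tau$.
\end{proposition}

\begin{proof}
Call this automorphism $g$. Then $(g\times1)^*\cE$ and $\Psi(\cE)$ differ by a line bundle on $X$. The class $v(\Psi\cE)$ is obtained from $v(\cE)$ by applying $R$ to $H^*(S)$ and the sign $(-1)^i$ to $H^{2i}(X)$. Hence $g^*\theta(x)=-\theta(Rx)$ for $x\in v^\perp$. So $g^*$ fixes $\ell$ and acts as $-1$ on $\ell^\perp$.
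\end{proof}

\section{The symmetric complex}

In sections 4.1--4.3, $(X,L)$ is the pair constructed in section 3.3. We compute one class in the K-theory of $X$ in two ways.

\subsection{Grothendieck--Riemann--Roch}
On $X\times X\times S\times S$, let $\cE_i$ be the pullback of $\cE$ from the $i$-th copies of $X$ and $S$. Push forward to $X\times X$ to obtain the perfect complex
$$\cB=Rp_*\big(\cE_1^\vee\otimes\cE_2^\vee\otimes I_\Delta\big)[2j].$$
Exchanging the two copies of $X$ and the two copies of $S$ makes $\cB$ equivariant for the involution $s(x,y)=(y,x)$. The restriction of $\cB$ to the diagonal of $X\times X$ therefore splits into eigensummands $\cB^+\oplus\cB^-$. Put
$$\beta=[\cB^+]-[\cB^-]\in K(X).$$

\begin{proposition}\label{grr}
The class $\beta$ has rank $0$, and $c_1(\beta)=\pm6\ell$.
\end{proposition}

\begin{proof}
We use the equivariant exact sequence
$$0\to I_\Delta\to\cO_{S\times S}\to\cO_\Delta\to0.$$
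On the diagonal of $X\times X$, the middle term contributes $Rp_*\cE^\vee\otimes Rp_*\cE^\vee$ and the last term contributes $Rp_*(\cE^\vee\otimes\cE^\vee)$. In both cases $s$ exchanges the two tensor factors. For any perfect complex $V$, the difference $[\Sym^2V]-[\wedge^2V]$ is the Adams operation $\psi^2[V]$. Hence
$$\beta=\psi^2\big(Rp_*\cE^\vee\big)-Rp_*\big(\psi^2\cE^\vee\big).$$
Recall that $\ch_i\circ\,\psi^2=2^i\ch_i$ and $\td(S)=1+2[\mathrm{pt}]$. Writing $\gamma_i=\ch_i(\cE^\vee)$, we get
\begin{eqnarray*}
\ch_i(\beta)&=&2^i\,p_*\big(\gamma_{i+2}+2[\mathrm{pt}]\gamma_i\big)-p_*\big(2^{i+2}\gamma_{i+2}+2^{i+1}[\mathrm{pt}]\gamma_i\big)\\
&=&-3\cdot2^i\,p_*\gamma_{i+2}.
\end{eqnarray*}
For $i=0$ this vanishes, since an object with Mukai vector in $\Lambda_0$ has $\ch_2=0$. For $i=1$ it equals $6\,p_*\ch_3(\cE)$, and we apply (\ref{eqn:ell}).
\end{proof}

\subsection{Restriction to the fixed locus}

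\begin{proposition}\label{restriction}
Let $W$ be a component of $F$. There are a sign $\epsilon$ and a line bundle $A$ on $W$ such that
$$\beta|_W=\epsilon\,[A]\cdot\big([T_W]-[T_W^\vee]\big).$$
\end{proposition}

\begin{proof}
By (\ref{eqn:sym}) and Proposition \ref{modular}, $\cB$ is the tensor product of $(1\times\tau)^*R\mathcal{H}om_p(\cE_1,\cE_2)$ with a line bundle. Its fiber at $(x,y)$ is $\RHom(E_x,E_{\tau y})$. Consider the graph
$$\Gamma=\{(\tau y,y):y\in X\},$$
which is invariant under $s$. The cohomology sheaves $\cH^i$ of the derived restriction $\cB|_\Gamma$ are locally free with fibers $\mathrm{Ext}^i(E_x,E_x)$. So $\cH^0$ and $\cH^2$ are line bundles, $\cH^1$ has rank $2n$, and the others vanish.

Let $N_\Gamma$ be the normal bundle of $\Gamma$. Restricting $\cB$ to the first infinitesimal neighborhood of $\Gamma$ gives a connecting homomorphism
$$N_\Gamma\otimes\cH^0\to\cH^1 .$$
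It is functorial, hence $s$-equivariant. Up to sign, it sends a first order deformation of $E_{\tau y}$, tensored with the identity map, to the Kodaira--Spencer class of that deformation. Since $\cE$ is universal, it is an isomorphism.

Embed $W$ in $\Gamma$ by $x\mapsto(x,x)$. At such a point, identify $N_\Gamma$ with $T_xX$ by $(a,b)\mapsto d\tau(b)-a$. Since
$$d\tau(a)-b=-d\tau\big(d\tau(b)-a\big),$$
the involution $s$ acts on $N_\Gamma|_W=T_X|_W$ as $-d\tau$. Its $(-1)$-eigenbundle is $T_W$. Its $(+1)$-eigenbundle is the normal bundle of $W$, which is $T_W^\vee$.

Put $A=\cH^0|_W$. The trace map gives an isomorphism of line bundles $\cH^2|_W\cong A$. Let $s$ act on $\cH^0|_W$ and $\cH^2|_W$ by the signs $\epsilon$ and $\epsilon'$. Adding the contributions of $\cH^0$, $\cH^1$ and $\cH^2$, we find
$$\beta|_W=[A]\cdot\Big(\epsilon-\epsilon\big([T_W^\vee]-[T_W]\big)+\epsilon'\Big).$$
The rank of this class is $\epsilon+\epsilon'$, which is zero by Proposition \ref{grr}.
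\end{proof}

\subsection{Proof of Theorem \ref{key}}
Propositions \ref{grr} and \ref{restriction} give
$$2\epsilon\,c_1(W)=c_1(\beta)|_W=\pm6\ell.$$
So $K_W\equiv\pm3L$ for the pair of section 3.3. By (B), the same holds for every pair. \qed

\subsection{The signs}
Suppose that $e=1$. Then $F$ is connected by (A). By Proposition \ref{initial}, $P_F(1)$ is the coefficient of $t^n$ in $(1-t)^{-3}$, which is not zero. Lemma \ref{fano} excludes $K_F\equiv-3L$, so $K_F\equiv3L$. This proves part (1) of Theorem \ref{main}.

\begin{lemma}\label{parity}
If $e=2$, then at least one component $W$ of $F$ has $K_W\equiv3L$.
\end{lemma}

\begin{proof}
Write $n=4k$. The Riemann--Roch formula for manifolds of $K3^{[n]}$-type \cite{EGL} gives
$$\dim H^0(X,L)=\binom{n+2}{2}=(2k+1)(4k+1).$$
This number is odd, so the trace of an involution of $H^0(X,L)$ cannot vanish. By Lemmas \ref{lefschetz} and \ref{fano}, the two components cannot both have canonical class $-3L$. Now apply Theorem \ref{key}.
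\end{proof}

One of the two components is Fano, by \cite{FMOS2} or by section 5.2 below. Together with Theorem \ref{key} and Lemma \ref{parity}, this proves part (2) of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{hilbert}}
Since $K_F\equiv3L$, we have $\chi(F,L^k)=P_F(2k-3)$. Substituting $m=2k-3$ in Proposition \ref{initial} gives the first formula for $n\geq2$. The coefficients of $t^0$ and $t^1$ are $1$ and $6k-9$, as required for a point and a plane sextic.

Put $a=(k-1)(2k-1)$ and $b=(k-2)(2k-5)$. The logarithm of the generating series is
$$(a-b)\,t+(a+b)\frac{t^2}{2}+(a-b)\frac{t^3}{3}+\cdots,$$
where $a-b=6k-9$ and $a+b=4k^2-12k+11$. Replace $t$ by $t/k$ and let $k\to\infty$. We obtain
$$\sum_{n\geq0}\frac{t^n}{n!}\int_{F_n}\ell^{\,n}=e^{6t+2t^2}.$$
Replacing $t$ by $3t$ gives the formula for $K_{F_n}^n$. \qed

\section{Application to the Fano component}

\subsection{Sheaves of rank two on the double plane}
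Let $n=4k$, and let $\varphi:S_0\to\bP^2$, $\iota$ and $H$ be as in section 2.3. Let $C\subset S_0$ be the fixed curve of $\iota$. Let $M$ be the moduli space of Gieseker semistable sheaves on $S_0$ with Mukai vector
$$v=(2,H,1-2k).$$
These sheaves have $c_2=2k+2$. They are slope stable, because $\Pic(S_0)=\bZ H$. By \cite{Yos}, $M$ is a fine moduli space of $K3^{[n]}$-type and $H^2(M,\bZ)\cong v^\perp$. So $M$ has Picard number $2$. The involution $E\mapsto\iota^*E$, again denoted $\iota$, acts as $1$ on $\Pic(M)$ and as $-1$ on its orthogonal complement.

Let $D\in|H|$ be a smooth curve. It has genus $2$, and $\chi(E|_D)=0$ for all $E\in M$. Let $L$ be the line bundle on $M$ with fibers
$$L_E=\det R\Gamma(D,E|_D)^{-1}.$$
It does not depend on $D$. Its class corresponds to $\pm(0,H,1)\in v^\perp$, which has square $2$ and is congruent to $v$ modulo $2$. So $q(L)=2$ and $L$ has divisibility $2$.

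By the theorem of J.~Li \cite{Li}, \cite[section 8.2]{HL}, $L$ is semiample, and the associated morphism $\rho:M\to Z_0$ identifies two sheaves exactly when they have the same double dual and the same cycle of singularities. So a point of $Z_0$ is a pair $(E,\zeta)$, where $E$ is a stable vector bundle and $\zeta$ is an effective zero cycle of degree $2k+2-c_2(E)$. The open set $M^\circ$ of vector bundles maps isomorphically to its image.

The sheaves with $\deg\zeta=i$ form a set of dimension at most $(2n-4i)+3i$. The same estimate shows that the moduli space with $c_2=2k+1$, which is nonempty of dimension $2n-4$, contains vector bundles. The sheaves with $\deg\zeta=1$ therefore form a divisor in $M$, and $\rho$ contracts this divisor along projective lines. Thus Lemma \ref{smoothing} applies and gives a family $(\cZ,\cL,\iota)$ over $\mathbb{D}$.

Every $D\in|H|$ is $\iota$-invariant, so pullback of cohomology classes lifts $\iota$ to $L$. Since $|H|$ is connected, this lift does not depend on $D$. We choose the lift to $\cL$ which extends it. Let $\cW\subset\cZ$ be the set of fixed points over which $\iota$ acts on $\cL$ by $-1$. It is a closed analytic subset. For $t\neq0$, its fiber $W_t$ is a union of components of the fixed locus of $\tau$.

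\begin{lemma}\label{central}
The map $E'\mapsto\varphi^*E'$ identifies the open set $N_k^\circ\subset N_k$ of vector bundles with $W_0\cap M^\circ$. The rest of $W_0$ has dimension at most $n-2$.
\end{lemma}

\begin{proof}
Let $(E,\zeta)$ be a fixed point of $Z_0$. Then $\zeta$ is invariant, and the simple bundle $E$ has a linearization, unique up to sign. Let $c\in\{0,2,-2\}$ be the trace of $\iota$ on the fibers of $E$ along the connected curve $C$.

Choose $D$ smooth and disjoint from $\zeta$. The fiber of $\cL$ at $(E,\zeta)$ is then $\det R\Gamma(D,E|_D)^{-1}$. Let $\chi^+$ and $\chi^-$ be the Euler characteristics of the two eigensummands of $R\Gamma(D,E|_D)$. The involution has six fixed points on $D$, so the holomorphic Lefschetz formula gives $\chi^+-\chi^-=3c$. Also $\chi^++\chi^-=0$. Hence $\iota$ acts on the determinant by $(-1)^{\chi^-}=(-1)^{3c/2}$.

It follows that $(E,\zeta)$ lies in $W_0$ if and only if $c=\pm2$. This means that one of the two linearizations is trivial along $C$, that is, $E=\varphi^*E'$ for a unique bundle $E'$ on $\bP^2$. Such a bundle $E'$ has $c_1=1$ and is stable. Conversely, the pullback of a stable bundle with $c_1=1$ is slope semistable, hence stable. Taking $\zeta=0$, we get a bijective morphism of smooth varieties $N_k^\circ\to W_0\cap M^\circ$, which is an isomorphism.

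If $c_2(E')=k+1-i$ with $i\geq1$, then $E'$ depends on $n-4i$ parameters. The invariant cycle $\zeta$ has degree $2i$, so it depends on at most $2i$ parameters. The total is at most $n-2$.
\end{proof}

\begin{lemma}\label{plane}
Under the morphism $N_k\to M$ given by $E'\mapsto\varphi^*E'$, the class $c_1(L)$ pulls back to $2\mu(h)$. Moreover $c_1(N_k)=6\mu(h)$.
\end{lemma}

\begin{proof}
For a family $\cE$ of sheaves of rank two, put $\delta(\cE)=4c_2(\cE)-c_1(\cE)^2$. Since $\chi(E|_D)=0$, the Grothendieck--Riemann--Roch formula on $D$ gives $c_1(L)=\frac14p_*(\delta(\cE)\,[D])$. The first assertion follows because $\varphi_*[D]=2h$.

The tangent bundle of $N_k$ has class $1-Rp_*R\mathcal{H}om(\cE',\cE')$. The complex $R\mathcal{H}om(\cE',\cE')$ has $\ch_2=-\delta(\cE')$ and no odd Chern characters. Hence
$$c_1(N_k)=p_*\big(\delta(\cE')\cdot\tfrac32h\big)=6\mu(h).\qedhere$$
\end{proof}

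\subsection{Proof of Theorem \ref{donaldson}}
The family $\cZ\to\mathbb{D}$ is smooth along $M^\circ$, so $\cW\to\mathbb{D}$ is smooth along $N_k^\circ$. Choose $m$ such that $\cL^m$ is relatively very ample, and intersect $\cW$ with the zero sets of $n-1$ general sections of $\cL^m$. By Lemma \ref{central} and Bertini's theorem, the central fiber of the intersection is a smooth complete curve $B_0\subset N_k^\circ$. It is nonempty, since $N_k^\circ$ is dense in $N_k$. After shrinking $\mathbb{D}$, we obtain a smooth proper family of curves $B_t\subset W_t$.

The degrees of $\cL$ and of the relative canonical bundle of $\cW$ on $B_t$ do not depend on $t$. By Lemma \ref{plane}, for $t\neq0$ we get
$$\int_{W_t}\ell^{\,n}=\int_{N_k}\big(2\mu(h)\big)^n>0,\qquad
\int_{W_t}c_1(W_t)\,\ell^{\,n-1}=3\int_{W_t}\ell^{\,n}.$$
By Theorem \ref{key}, each component of $W_t$ has $c_1=\pm3\ell$. The second equality forces $c_1=3\ell$ on all of them. In particular the fixed locus has a Fano component. By (A) and Lemma \ref{parity} it has at most one, so $W_t=\Sigma$. The first equality is then the assertion of Theorem \ref{donaldson}. \qed

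\end{document}
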